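\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\arabic*)}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathcal Z}
\newcommand{\St}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\Law}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\AW}{\mathcal{AW}}
\newcommand{\AWb}{\overline{\mathcal{AW}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title[Adapted topologies and Wiener's innovation problem]{Adapted Weak Topologies over an Infinite Horizon and Wiener's Innovation Problem}
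\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For processes with finitely many time steps, Hellwig's information topology is the topology of the nested distance, and a theorem of Eder describes its compact sets. We determine what remains of this for stationary processes, where the nested distance is taken per unit of time. The answer is tied to a problem of Wiener from 1958: which stationary processes can be written as $X_t=f(\dots,U_{t-1},U_t)$ with $U$ i.i.d.?

We show that the two topologies agree at a stationary law exactly when it has such a representation in which $U$ carries no advance information about $X$. This happens exactly when the nested distance between the futures of two independent pasts grows sublinearly. If the one-step predictions have no atoms, $U$ can then be chosen to generate the same filtration as $X$. We also characterize the compact sets of such laws.

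Finally we show that the direction of time is an obstruction even if advance information is allowed. There is a finite-valued process which is a function of the future of an i.i.d.\ sequence, and hence Bernoulli, but is not a function of the past of any i.i.d.\ sequence.
\end{abstract}

\maketitle

\section{Introduction}

Think of a switch which is on or off with probability $1/2$ and which is flipped with probability $1/n$ at every time $t\in\ZZ$. Compare it with a switch that is never touched. For large $n$, an observer who has seen the whole past makes almost the same forecasts in the two models, for tomorrow or for the next thousand days. In the long run, however, the models have little in common. Under every stationary coupling they disagree half of the time.

Over a finite horizon this cannot happen. The information topology of Hellwig \cite{He96} compares forecasts. The nested distance of Pflug and Pichler \cite{PP12} compares paths, using couplings that respect the flow of information. Backhoff-Veraguas, Bartl, Beiglb\"ock and Eder \cite{BBBE} proved that they give the same topology, and Eder \cite{Ed19} characterized its compact sets by a modulus of continuity. The theory has since been extended to general filtrations \cite{BBP} and to continuous time \cite{BBPSZ}. In all these results the distant future is absent or discounted. For long-run averages one needs the nested distance per unit of time, an adapted counterpart of Ornstein's $\bar d$-distance, which has been studied for Markov chains in \cite{OMN}. We would like to know at which laws it still gives the information topology, and what the compact sets are.

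These questions lead to a much older one. Wiener \cite{Wi58} proposed to reduce nonlinear prediction to the independent case by writing a stationary process as $X_t=f(\dots,U_{t-1},U_t)$, where the i.i.d.\ variable $U_t$ is the news arriving at time $t$. He expected a trivial remote past to be the essential requirement. Representations of this form were found for classes of Markov chains \cite{Ro59,Ha63}, and they are now a standard assumption in time series analysis \cite{Wu05}. Rosenblatt \cite{Ro09} pointed out that a trivial remote past is not enough, because the process need not be Bernoulli, that is, it need not even be a two-sided function of an i.i.d.\ sequence. This leaves two questions. What is the right condition for news variables to exist? And if any i.i.d.\ sequence is allowed, is being Bernoulli enough for a finite-valued process? We answer both.

We first give the definitions. Let $\Z$ be a Polish space with a complete metric $\rho\le1$, and let $\St$ be the set of stationary laws on $\Z^\ZZ$. The past $X_{\le t}=(\dots,X_{t-1},X_t)$ is a point of the space $\Z^-$ of left-infinite sequences. On $\Z^-$ and $\Z^\N$ we use the sum of the coordinate distances with weights $\frac12,\frac14,\dots$, again denoted by $\rho$. Spaces of probability measures carry the $1$-Wasserstein metric $\W$.

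For $\mu\in\St$ let $\mu^-$ be the law of $X_{\le0}$, and fix a Borel version
\[
 \kappa_\mu(p)=\Law^\mu(X_1\mid X_{\le0}=p)
\]
of the one-step prediction. Iterating $\kappa_\mu$ from $p$ gives the conditional law $\mu_p$ of the whole future.

\begin{definition}
The \emph{information topology} on $\St$ is the initial topology of the map $\I$ which sends $\mu$ to the law of $(p,\mu_p)$ for $p\sim\mu^-$.
\end{definition}

A pair of processes $(X,Y)$ is \emph{bicausal at time $t$} if
\[
 \Law(X_{t+1}\mid X_{\le t},Y_{\le t})=\Law(X_{t+1}\mid X_{\le t})
\]
and the same holds with $X$ and $Y$ exchanged. It is \emph{bicausal} if this is true at all times. For laws $\alpha,\beta$ on $\Z^N$, the nested distance $\AW_N(\alpha,\beta)$ is the infimum of $\frac1N\sum_{t=1}^N\E\rho(X_t,Y_t)$ over bicausal couplings. We apply it to laws on $\Z^\N$ by restricting them to the first $N$ steps.

\begin{definition}
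For $\mu,\nu\in\St$, the \emph{stationary nested distance} $\AWb(\mu,\nu)$ is the infimum of $\E\rho(X_0,Y_0)$ over all stationary bicausal pairs with $X\sim\mu$ and $Y\sim\nu$.
\end{definition}

The central notion of this paper is the following.

\begin{definition}[Modulus of Memory]
The \emph{modulus of memory} of $\mu\in\St$ is
\[
 m_\mu(N):=\iint\AW_N(\mu_p,\mu_q)\d\mu^-(p)\d\mu^-(q).
\]
We call $\mu$ \emph{forgetful} if $m_\mu(N)\to0$ as $N\to\infty$.
\end{definition}

\begin{definition}
A \emph{one-sided representation} of $\mu\in\St$ consists of an i.i.d.\ sequence $U$ in a Polish space and a Borel map $f$ such that $X_t:=f(U_{\le t})$ has law $\mu$. The $U_t$ are \emph{innovations} if in addition
\[
 \Law(X_{t+1}\mid U_{\le t})=\Law(X_{t+1}\mid X_{\le t}).
\]
They are \emph{invertible} innovations if $\sigma(U_{\le t})=\sigma(X_{\le t})$ up to null sets.
\end{definition}

\begin{theorem}\label{thm:main}
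For $\mu\in\St$ the following are equivalent.
\begin{enumerate}
\item\label{it:top} Every sequence in $\St$ which converges to $\mu$ in the information topology converges to $\mu$ in $\AWb$.
\item\label{it:markov} $\mu$ is an $\AWb$-limit of Markov chains of finite order on finite subsets of $\Z$ with strictly positive transition probabilities.
\item\label{it:forget} $\mu$ is forgetful.
\item\label{it:innov} $\mu$ has a one-sided representation by innovations.
\end{enumerate}
Moreover, $\mu$ has invertible innovations which are uniform on $[0,1]$ iff these conditions hold and $\kappa_\mu(p)$ has no atoms for $\mu^-$-almost all $p$.
\end{theorem}

Convergence in $\AWb$ always implies convergence in the information topology, so \ref{it:top} says that the two topologies agree at $\mu$. To describe compact sets we combine the modulus of memory with Eder's modulus of continuity, which here reads
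\[
 \omega_\mu(\delta):=\sup\big\{\E\,\W(\kappa_\mu(p),\kappa_\mu(q)) : p,q\sim\mu^-,\ \E\rho(p,q)\le\delta\big\}.
\]

\begin{theorem}\label{thm:compact}
The forgetful laws form a closed subset of $(\St,\AWb)$. A set $K$ of forgetful laws is relatively compact for $\AWb$ iff
\begin{enumerate}
\item\label{it:tight} the laws of $X_0$ under $\mu\in K$ are tight,
\item\label{it:cont} $\lim_{\delta\searrow0}\sup_{\mu\in K}\omega_\mu(\delta)=0$, and
\item\label{it:mem} $\lim_{N\to\infty}\sup_{\mu\in K}m_\mu(N)=0$.
\end{enumerate}
\end{theorem}

A general one-sided representation is much more flexible than one by innovations. It may, for instance, decide the values of $X$ a million steps ahead of time. Every finite-valued Bernoulli process is a $\bar d$-limit of finite-window functions of an i.i.d.\ sequence, and a delay makes each of these one-sided. One might therefore expect the limit to have a one-sided representation too. This is false.

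\begin{theorem}\label{thm:counter}
There is a stationary process $Y$ with finitely many values which has the form $Y_t=g(V_t,V_{t+1},\dots)$ for an i.i.d.\ sequence $V$, but has no one-sided representation.
\end{theorem}

Theorem \ref{thm:main} is modelled on Ornstein's equivalence of the finitely determined, very weak Bernoulli and Bernoulli properties \cite{Or74}. The closest earlier result is that of Hoffman and Rudolph \cite{HR02}. They proved a theorem of this kind, including invertibility, for processes whose one-step predictions are uniform on a fixed finite number of points. Their tree very weak Bernoulli condition corresponds to \ref{it:forget}. The use of nested transport distances to decide whether a filtration has an independent generating sequence goes back to Vershik \cite{Ve95}, who does not ask for stationarity. We use Baire's theorem on a space of couplings as in the Burton--Rothstein approach to Ornstein theory, see \cite{BKS}. Hiding randomness in insignificant digits is familiar from the finite-horizon denseness results for adapted maps \cite{BL18,BPS22}.

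One-sided codes between Bernoulli systems were constructed by Ornstein and Weiss \cite{OW75}, but we know of no earlier example as in Theorem \ref{thm:counter}. Its cascade of scales is reminiscent of \cite{DFST}, where innovations are ruled out. The new difficulty is to rule out advance information as well. We do not obtain an intrinsic criterion for general one-sided representations.

\section{Properties of the Modulus of Memory}

\subsection{From finitely to infinitely many time steps}

We use three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:nested} $\AW_N$ is a metric. Backward recursion yields an optimal bicausal coupling as a composition of one-step couplings, and these can be chosen to be Borel functions of the two marginals and the history \cite{PP12,BBLZ,BBP}.
\item\label{f:lusin} Let $(A_n,B_n)\to(A,B)$ in law, where the laws of $A_n$ and of $B_n$ do not depend on $n$. Then $(f(A_n),g(B_n))\to(f(A),g(B))$ in law for all Borel maps $f,g$ into Polish spaces. This follows from Lusin's theorem.
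\item\label{f:eder} Let $(A_n,B_n)\to(A,B)$ in law in a product of bounded Polish metric spaces, where $B$ is a Borel function of $A$. If the pairs are coupled so that $\E\rho(A_n,A)\to0$, then $\E\rho(B_n,B)\to0$ \cite[Lemma 4.2]{Ed19}.
\end{enumerate}

The first lemma allows us to build couplings forward in time and make them stationary afterwards. The two state spaces may be different.

\begin{lemma}\label{lem:cesaro}
The stationary bicausal couplings of two stationary laws $\mu,\nu$ form a nonempty weakly compact set. If a coupling of $\mu$ and $\nu$ is bicausal at all times $t\ge0$, then the averages of its first $n$ shifts have a limit point in this set.
\end{lemma}
\begin{proof}
The set of all couplings is compact. Bicausality at time $0$ means that
\[
 \E\Big[\Big(g(X_1)-\int g\d\kappa_\mu(X_{\le0})\Big)\psi(X_{\le0},Y_{\le0})\Big]=0
\]
for bounded continuous $g,\psi$, and similarly for $Y$. These conditions are linear, and they are closed by \ref{f:lusin}. They hold for the product coupling and for the averages in the statement. Limit points of the averages are stationary, so they are bicausal at all times.
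\end{proof}

Let $\I_1(\mu)$ be the law of $(p,\kappa_\mu(p))$ for $p\sim\mu^-$, and put
\[
 d_N(\mu,\nu):=\inf\big\{\E\,\AW_N(\mu_p,\nu_q): p\sim\mu^-,\ q\sim\nu^-\big\}.
\]

\begin{lemma}\label{lem:metric}
$\AWb$ is a metric, $d_N\le\AWb$, and $\I$ and $\I_1$ are continuous for $\AWb$.
\end{lemma}
\begin{proof}
Let $(X,Y)$ be stationary and bicausal, with $c=\E\rho(X_0,Y_0)$. Conditionally on $(X_{\le0},Y_{\le0})=(p,q)$, the two futures form a bicausal coupling of $\mu_p$ and $\nu_q$. So each of $\E\rho(p,q)$, $\E\,\W(\mu_p,\nu_q)$, $\E\,\W(\kappa_\mu(p),\kappa_\nu(q))$ and $\E\,\AW_N(\mu_p,\nu_q)$ is at most $c$. This proves everything except the triangle inequality.

For that, glue stationary bicausal pairs $(X,Y)$ and $(Y,Z)$ conditionally independently over $Y$. Then
\[
 \Law(Z_{\le t}\mid X,Y)=\Law(Z_{\le t}\mid Y)=\Law(Z_{\le t}\mid Y_{\le t}).
\]
Hence adding $Z_{\le t}$ to $(X_{\le t},Y_{\le t})$ does not change the conditional law of $X_{t+1}$. By symmetry $(X,Z)$ is bicausal.
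\end{proof}

The next argument is the step-by-step coupling of \cite{BBBE}, started from an infinite past.

\begin{lemma}\label{lem:onestep}
$\mu^n\to\mu$ in the information topology iff $\I_1(\mu^n)\to\I_1(\mu)$. In this case $d_N(\mu^n,\mu)\to0$ for every $N$.
\end{lemma}
\begin{proof}
$\I_1$ is a continuous function of $\I$. Conversely, assume $\I_1(\mu^n)\to\I_1(\mu)$. Couple $X_{\le0}\sim\mu^-$ and $Y^n_{\le0}\sim(\mu^n)^-$ so that $\E\rho(X_{\le0},Y^n_{\le0})\to0$. For $t\ge0$ draw $(X_{t+1},Y^n_{t+1})$ from an optimal coupling of $\kappa_\mu(X_{\le t})$ and $\kappa_{\mu^n}(Y^n_{\le t})$. Then $X\sim\mu$ and $Y^n\sim\mu^n$, and the pair is bicausal at all $t\ge0$.

If $\E\rho(X_{\le t},Y^n_{\le t})\to0$, then stationarity and \ref{f:eder} give
\[
 \E\rho(X_{t+1},Y^n_{t+1})=\E\,\W\big(\kappa_\mu(X_{\le t}),\kappa_{\mu^n}(Y^n_{\le t})\big)\to0.
\]
By induction $\E\rho(X_t,Y^n_t)\to0$ for every $t$. Conditioning on the two pasts at time $0$ now gives $\I(\mu^n)\to\I(\mu)$ and $d_N(\mu^n,\mu)\to0$.
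\end{proof}

\subsection{Basic properties of the modulus of memory}

The modulus of memory bounds what is lost in passing from horizon $N$ to an infinite horizon.

\begin{lemma}\label{lem:ineq}
For all $\mu,\nu\in\St$ and all $N$,
\begin{align}
 |m_\mu(N)-m_\nu(N)|&\le2\,\AWb(\mu,\nu),\label{eq:lip}\\
 \AWb(\mu,\nu)&\le d_N(\mu,\nu)+2m_\mu(N).\label{eq:block}
\end{align}
\end{lemma}
\begin{proof}
Take two independent copies of a coupling of $\mu^-$ and $\nu^-$. The triangle inequality for $\AW_N$ gives $|m_\mu(N)-m_\nu(N)|\le2d_N(\mu,\nu)$, and \eqref{eq:lip} follows.

Now let $(p,q)$ and $(p',q)$ be any two couplings of $\mu^-$ and $\nu^-$, glued over $q$. Let $p''\sim\mu^-$ be independent of them. Passing from $\mu_p$ through $\mu_{p''}$ and $\mu_{p'}$ to $\nu_q$, and then optimizing over $(p',q)$, we get
\begin{equation}\label{eq:any}
 \E\,\AW_N(\mu_p,\nu_q)\le2m_\mu(N)+d_N(\mu,\nu)
\end{equation}
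for \emph{every} coupling $(p,q)$. Start with independent pasts at time $0$. At each of the times $0,N,2N,\dots$, draw the next $N$ steps from an optimal bicausal coupling of the two conditional laws. The result is a coupling of $\mu$ and $\nu$ which is bicausal at all $t\ge0$. By \eqref{eq:any} its mean cost on each block is at most the right side of \eqref{eq:block}. Apply Lemma \ref{lem:cesaro}.
\end{proof}

\begin{lemma}\label{lem:markov}
The Markov chains in Theorem \ref{thm:main}\ref{it:markov} are forgetful, and they are dense in $\St$ for the information topology.
\end{lemma}
\begin{proof}
For a chain of order $k$, run two copies independently until their last $k$ symbols agree, and identically from then on. This coupling is bicausal, and the expected waiting time is bounded. So the chain is forgetful.

Let $\mu\in\St$. Choose Borel maps $r_k:\Z\to\Z$ with finite ranges $\Z_k$ such that $\sigma(r_k)$ increases and $r_k(z)\to z$ for all $z$. By martingale convergence,
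\[
 \Law^\mu\big(r_k(X_1)\bigm| r_k(X_{1-k}),\dots,r_k(X_0)\big)\to\kappa_\mu(X_{\le0})
\]
in probability. Mix the law of $(r_k(X_{1-k}),\dots,r_k(X_1))$ with the uniform law on $\Z_k^{k+1}$, giving the latter weight $\eps_k>0$. Let $\nu^k$ be the stationary Markov chain of order $k$ with this $(k+1)$-dimensional marginal. Its transitions are strictly positive. As $\eps_k\to0$ with $k$ fixed, they tend to the conditional laws displayed above, on all words of positive $\mu$-probability. The part of the past before time $1-k$ has weight $2^{-k}$ in the metric. So $\I_1(\nu^k)\to\I_1(\mu)$ if $\eps_k$ is small enough, and Lemma \ref{lem:onestep} applies.
\end{proof}

\begin{lemma}\label{lem:necessary}
A law with a one-sided representation by innovations is forgetful.
\end{lemma}
\begin{proof}
Let $X_t=f(U_{\le t})$ and $X'_t=f(U'_{\le t})$, where $U'$ agrees with $U$ at positive times and is an independent copy at all other times. The pasts $X_{\le0}$ and $X'_{\le0}$ are independent. By the innovation property $(X,X')$ is bicausal at all $t\ge0$. Therefore $m_\mu(N)\le\frac1N\sum_{t=1}^N\E\rho(X_t,X'_t)$. The summands tend to $0$ as $t\to\infty$, because $f$ is a limit in probability of functions of finitely many coordinates.
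\end{proof}

\section{Relative Compactness in the Stationary Nested Topology}

We can now prove the topological parts of our results.

\begin{proof}[Proof of the equivalence of \ref{it:top}, \ref{it:markov} and \ref{it:forget} in Theorem \ref{thm:main}]
By Lemma \ref{lem:markov}, \ref{it:top} implies \ref{it:markov}. By \eqref{eq:lip} the forgetful laws are closed for $\AWb$, so \ref{it:markov} implies \ref{it:forget}. If $\mu^n\to\mu$ in the information topology, then Lemma \ref{lem:onestep} and \eqref{eq:block} give $\limsup_n\AWb(\mu^n,\mu)\le2m_\mu(N)$ for every $N$. So \ref{it:forget} implies \ref{it:top}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Closedness was just shown. Let $\mathcal F$ be the space of laws on $\Z^-\times\mathcal P(\Z)$ which are concentrated on the graph of a Borel map. By \cite[Theorem 2.10 and Lemma 3.3]{Ed19}, the set $\I_1[K]$ is relatively compact in $\mathcal F$ iff the laws of $(X_{\le0},X_1)$ under $\mu\in K$ are tight and \ref{it:cont} holds. By stationarity this tightness is the same as \ref{it:tight}.

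Let $K$ be relatively compact. Since $\I_1$ is continuous, \ref{it:tight} and \ref{it:cont} follow. By \eqref{eq:lip} the functions $\mu\mapsto m_\mu(N)$ are equicontinuous. They tend to $0$ pointwise on the compact closure of $K$, hence uniformly. This is \ref{it:mem}.

Conversely, assume the three conditions. Any sequence in $K$ has a subsequence $(\mu^n)$ which converges weakly to some $\mu\in\St$ and for which $\I_1(\mu^n)$ converges to the law of $(p,F(p))$, where $p\sim\mu^-$ and $F$ is Borel. Passing to the limit in the law of $(X_{\le0},X_1)$ shows that $F=\kappa_\mu$ almost surely. So $\I_1(\mu^n)\to\I_1(\mu)$. By Lemma \ref{lem:onestep} and \eqref{eq:block},
\[
 \limsup_n\AWb(\mu^n,\mu)\le2\sup_{\nu\in K}m_\nu(N)
\]
for every $N$, and the right side tends to $0$.
\end{proof}

\section{Construction of Innovations}

In this section we complete the proof of Theorem \ref{thm:main}. Let $H=[0,1]^\N$, with the metric $\sum_i2^{-i}|u_i-u'_i|$ and product Lebesgue measure $\lambda$. Fix $\mu\in\St$, and let $\C$ be the compact set of laws of stationary bicausal pairs $(X,U)$ with $X\sim\mu$ and $U\sim\lambda^{\ZZ}$. For $\gamma\in\C$ put
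\[
 e_X(\gamma):=\inf_f\int\rho\big(X_0,f(U_{\le0})\big)\d\gamma,\qquad
 e_U(\gamma):=\inf_g\int\rho\big(U_0,g(X_{\le0})\big)\d\gamma,
\]
where $f$ and $g$ range over Borel maps. By \ref{f:lusin} both functions are upper semicontinuous. Also, $e_X(\gamma)=0$ iff $X_0$ is almost surely a function of $U_{\le0}$, and likewise for $e_U$. We postpone the proofs of the following two lemmas.

\begin{lemma}\label{lem:denseX}
If $\mu$ is forgetful, then $\{e_X<\eps\}$ is dense in $\C$ for every $\eps>0$.
\end{lemma}

\begin{lemma}\label{lem:denseU}
If $\kappa_\mu(p)$ has no atoms for $\mu^-$-almost all $p$, then $\{e_U=0\}$ is dense in $\C$.
\end{lemma}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:necessary}, \ref{it:innov} implies \ref{it:forget}. If $\mu$ is forgetful, then Lemma \ref{lem:denseX} and Baire's theorem show that $\{e_X=0\}$ is a dense $G_\delta$ in $\C$. Each of its elements is a one-sided representation, and bicausality says that the $U_t$ are innovations.

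If in addition the predictions have no atoms, then $\{e_U=0\}$ is a dense $G_\delta$ as well. An element of the intersection gives invertible innovations. They can be made uniform on $[0,1]$, because $(H,\lambda)$ is isomorphic to the unit interval.

Conversely, invertible innovations are innovations. If they are uniform, then given $X_{\le0}$ the variable $U_1$ is both atomless and a function of $X_1$. So $X_1$ has no conditional atoms.
\end{proof}

In the two remaining proofs we fix $\gamma\in\C$ and a Borel version
\[
 \Gamma(p,u)=\Law^\gamma(X_1,U_1\mid X_{\le0}=p,\ U_{\le0}=u).
\]
By bicausality we may assume that $\Gamma(p,u)$ is a coupling of $\kappa_\mu(p)$ and $\lambda$ for all $(p,u)$. To \emph{draw} a variable from a kernel using a uniform variable means to apply a fixed Borel map which realizes the kernel. We check convergence in $\C$ on test functions $\varphi$ which depend only on the times in $(-w,0]$, are bounded by $1$, and are $1$-Lipschitz for the sum of the coordinate distances.

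\begin{proof}[Proof of Lemma \ref{lem:denseX}]
Fix $N$ and let $U\sim\lambda^\ZZ$. By rearranging coordinates, split $U_t$ into independent parts $U'_t,\xi_t,\zeta_t,\theta_t$. Here $U'_t\sim\lambda$ shares its first $N$ coordinates with $U_t$, and the other three parts are uniform on $[0,1]$.

Call $s$ a \emph{marker} if $\theta_s<1/N$. Call $s$ a \emph{restart} if its distance from the last marker $\le s$ is one of $0,N,2N,\dots$. Consecutive restarts $s<s'$ delimit a \emph{block} $(s,s']$ of length at most $N$. Any given time is a restart with probability at most $2/N$.

We first simulate $\gamma$ from $U$ alone. At a restart $s$, use $\zeta_s$ to draw an artificial history $(p_s,u_s)$ from the $\gamma$-law of $(X_{\le0},U_{\le0})$. For $t$ in the following block, extend this history by the pairs $(X',U')$ already produced in the block. Then use $\xi_t$ to draw $X'_t$ from the conditional law, given the second coordinate $U'_t$, of $\Gamma$ at the extended history. In this way $X'_t=f(U_{\le t})$ for a Borel map $f$ which does not depend on $t$. Given the whole sequence $\theta$, the process $(X',U')$ within a block is distributed as under $\gamma$.

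Next we let a true copy $X$ of the process follow the simulation. Take $X_{\le0}\sim\mu^-$ independent of $U$. Up to the first restart $s\ge0$, continue $X$ independently of $U$. At each restart $s\ge0$, choose the optimal coupling for $\AW_N(\mu_{X_{\le s}},\mu_{p_s})$. For $t$ in the following block, use fresh randomness to draw $X_t$ from the one-step kernel of this coupling, conditioned on its second coordinate being $X'_t$.

Given $(X_{<t},U_{<t})$, the law of $X'_t$ is the second marginal of that kernel. So the law of $X_t$ is its first marginal, $\kappa_\mu(X_{<t})$. This remains true if we also condition on all of $\theta$. Moreover $U_t$ is independent of $(X_{<t},U_{<t})$. Hence $X\sim\mu$, also conditionally on $\theta$, and $(X,U)$ is bicausal at all $t\ge0$.

Given $\theta$, the pasts $X_{\le s}$ and $p_s$ at a restart are independent with law $\mu^-$, since $\zeta_s$ was not used before. So the expected total cost of a block is at most $Nm_\mu(N)$, and
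\[
 \limsup_n\frac1n\sum_{t=1}^n\E\rho(X_t,X'_t)\le2m_\mu(N).
\]
Lemma \ref{lem:cesaro} and \ref{f:lusin} give $\gamma_N\in\C$ with $\int\rho(X_0,f(U_{\le0}))\d\gamma_N\le2m_\mu(N)$. In particular $e_X(\gamma_N)\to0$. The interval $(-w,0]$ lies in a single block except with probability at most $2w/N$. Comparing $(X,U)$ with $(X',U')$, we obtain
\[
 \Big|\int\varphi\d\gamma_N-\int\varphi\d\gamma\Big|\le w\big(2m_\mu(N)+2^{-N}\big)+\frac{4w}N .
\]
Thus $\gamma_N\to\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:denseU}]
Let $X\sim\mu$. Identify $\Z$ with a Borel subset of the line, and let $R_t$ be the distribution function of $\kappa_\mu(X_{<t})$ evaluated at $X_t$. As there are no atoms, $R_t$ is uniform and independent of $X_{<t}$. Furthermore $X_t=Q(X_{<t},R_t)$, where $Q(p,\cdot)$ is the quantile function of $\kappa_\mu(p)$.

Fix $N$. This time call $t$ a marker if $R_{t-N}<N^{-2}$. Call $s$ a \emph{start} if its distance from the last marker $\le s$ is a multiple of $N$ and there is no marker in $(s,s+N)$. The event $A$ that $0$ is a start is determined by $X_{\le0}$. The blocks $(s,s+N]$ following the starts are disjoint, and they miss any given time with probability at most $2/N$.

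Let $n$ be large. Distribute the binary digits of $R_t$ among three independent uniform variables $R'_t,\xi_t,\zeta_t$, so that $R'_t$ keeps the first $n$ digits. For a time $s$ define $(X',U')$ on $(-\infty,s+N]$ as follows. Put $X'_{\le s}=X_{\le s}$, and use $\zeta_{s+1}$ to draw $U'_{\le s}$ from the $\gamma$-conditional law of the $U$-past given this $X$-past. For $s<t\le s+N$ put $X'_t=Q(X'_{<t},R'_t)$. Then use $\xi_t$ to draw $U'_t$ from $\Gamma(X'_{<t},U'_{<t})$, conditioned on the first coordinate being $X'_t$. Up to time $s+N$, the pair $(X',U')$ has law $\gamma$.

The variables $X'_t$ and $X_t$ are the same Borel function of $(X_{\le s},R'_{s+1},\dots,R'_t)$ and of $(X_{\le s},R_{s+1},\dots,R_t)$ respectively. These two vectors have the same law, and their distance tends to $0$ as $n\to\infty$. By \ref{f:lusin} we can fix $n$ such that
\begin{equation}\label{eq:digits}
 \sum_{t=s+1}^{s+N}\E\rho(X_t,X'_t)\le N^{-2}.
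\end{equation}

On the block following a start $s$, let $U_t$ be the variable $U'_t$ just constructed. Outside the blocks, let $U_t$ be a fixed function of $R_t$ with law $\lambda$. Then $U_t$ is a function of $X_{\le t}$, the same one for every $t$. Given $X_{<t}$ it has law $\lambda$, because the second marginal of $\Gamma$ is always $\lambda$. So the law $\gamma_N$ of $(X,U)$ belongs to $\C$, and $e_U(\gamma_N)=0$.

Let $\varphi_i$ be the test function $\varphi$ shifted to the interval $(i-w,i]$. Split according to the position of time $0$ in its block. By stationarity, every $\beta\in\C$ satisfies
\[
 \Big|\int\varphi\d\beta-\sum_{i=w}^N\int\one_A\varphi_i\d\beta\Big|\le\frac{w+2}N .
\]
For the construction at $s=0$ we have $\E[\one_A\varphi_i(X',U')]=\int\one_A\varphi_i\d\gamma$, since $A$ depends only on $X_{\le0}=X'_{\le0}$. By \eqref{eq:digits} this differs from $\int\one_A\varphi_i\d\gamma_N$ by at most $N^{-2}$. Hence $|\int\varphi\d\gamma_N-\int\varphi\d\gamma|\le(2w+5)/N$, and $\gamma_N\to\gamma$.
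\end{proof}

\section{A Bernoulli Process without One-Sided Representation}

We now prove Theorem \ref{thm:counter}. The process consists of fair bits and of rare announcements, each giving a checksum of a long window of bits still to come. Whoever generates it forward in time has to adjust the last part of each window to meet the checksum. The adjustment depends on the rest of the window, and it is read in turn by shorter windows. Dependence on the remote past is thus handed down from scale to scale. Stopping it would require knowing a fixed proportion of a long window in advance, and a one-sided representation cannot do that on large scales.

\subsection{The process}

For $j\ge3$ put
\[
 L_j=4^j,\qquad k_j=2^{j+2},\qquad n_j=2^{j-3},\qquad\text{so that } n_jk_j=L_j/2 .
\]
We drop the index $j$ when it is fixed. The checksums are hash functions with approximate $n$-wise independence in the sense of \cite{WC81}. The last part $y$ of the window serves as the seed.

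\begin{lemma}\label{lem:hash}
There is a map $h_j:\{0,1\}^{10L}\times\{0,1\}^L\to\{0,1\}^k$ with the following property. If $\alpha$ is a subprobability on $\{0,1\}^k\times\{0,1\}^{10L}$ which gives each point mass at most $2^{-k/2}$, then the set
\[
 D(\alpha):=\Big\{y\in\{0,1\}^L:\ \alpha\{(c,x):h_j(x,y)=c\}>2n\,2^{-k/2}\Big\}
\]
has at most $2^{3L/4+1}$ elements.
\end{lemma}
\begin{proof}
Choose $h$ uniformly at random. Fix pairs $(c_1,x_1),\dots,(c_n,x_n)$ with distinct $x_i$. The number of $y$ such that $h(x_i,y)=c_i$ for all $i$ is binomial with mean $2^{L-nk}=2^{L/2}$. By Chernoff's bound it exceeds $2^{L/2+1}$ with probability at most $\exp(-2^{L/2}/3)$. There are at most $2^{11L^2}$ such tuples, and $L\ge64$. So there is a map $h_j$ for which this number is at most $2^{L/2+1}$ for every tuple.

For given $y$ let $S(y)$ be the sum of $\prod_i\alpha(c_i,x_i)$ over all ordered $n$-tuples of distinct points of $\{(c,x):h_j(x,y)=c\}$. Distinct points of this set have distinct $x$. Therefore $\sum_yS(y)\le2^{L/2+1}$. If $y\in D(\alpha)$, then the set keeps mass at least $n2^{-k/2}$ after fewer than $n$ points are removed. Hence $S(y)\ge2^{-nk/2}=2^{-L/4}$, and the bound on $|D(\alpha)|$ follows.
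\end{proof}

Let $(B_t)_{t\in\ZZ}$ be independent fair bits. Independently of $B$ and of each other, declare each time $s$ a \emph{$j$-marker} with probability $j/L_j$, for every $j\ge3$. Write
\[
 I_{j,s}=(s,s+10L_j],\qquad J_{j,s}=(s+10L_j,s+11L_j],
\]
and put
\[
 C^j_s:=\begin{cases}h_j(B_{I_{j,s}},B_{J_{j,s}})&\text{if $s$ is a $j$-marker,}\\ *&\text{otherwise.}\end{cases}
\]
Let $X_t=(B_t,(C^j_t)_{j\ge3})$. Almost surely $C^j_t=*$ for all but finitely many $j$, so $X$ has a countable state space. Let $V_t$ consist of $B_t$ and the set of $j$ for which $t$ is a $j$-marker. Then $V$ is i.i.d., and $X_t$ is a function of $V_t,V_{t+1},\dots$.

\begin{lemma}\label{lem:noonesided}
$X$ has no one-sided representation.
\end{lemma}

Before proving this we reduce the state space to a finite one, using the stationary queue of Loynes \cite{Lo62} run backward in time.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
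Write $X_t$ as a word: the bit $B_t$, then each checksum $C^j_t\ne*$ preceded by a separator, then an end mark. The length of a checksum identifies $j$, so the word determines $X_t$. The lengths $\ell_t$ of these words are i.i.d., with mean
\[
 2+\sum_{j\ge3}\frac j{L_j}(k_j+1)<\infty .
\]
Choose an integer $a$ larger than this mean, and let
\[
 M_t:=\sup_{n\ge0}\sum_{i=1}^n(\ell_{t+i}-a).
\]
The random walk has negative drift, so $M_t<\infty$ almost surely and $\PP(M_t=0)>0$. Also $M_{t-1}=\max(0,M_t+\ell_t-a)$.

Concatenate all the words into one text. We transmit it so that by time $t$ we have sent all words with index $\le t$ and the next $M_t$ letters. The piece sent at time $t$ has $\ell_t+M_t-M_{t-1}=\min(a,\ell_t+M_t)$ letters. Let $Y_t$ consist of this piece and of $\one_{\{M_t=0\}}$. Then $Y$ is stationary and finite-valued. Moreover $Y_t$ is a function of $X_t,X_{t+1},\dots$, and hence of $V_t,V_{t+1},\dots$.

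By ergodicity there is almost surely a last $s<t$ with $M_s=0$. The pieces sent at times $s+1,\dots,t$, read in order, begin with the words for $X_{s+1},\dots,X_t$. So $X_t$ is a fixed function of $Y_{\le t}$. A one-sided representation of $Y$ would therefore give one of $X$, contrary to Lemma \ref{lem:noonesided}.
\end{proof}

\subsection{Propagation of uncertainty}

\begin{proof}[Proof of Lemma \ref{lem:noonesided}]
Suppose that $X_t=f(U_{\le t})$ with $U$ i.i.d. For $T\in\N$ and a finite interval $J$, let $\pi_T(J)$ be the conditional probability $\PP(B_J=y\mid U_{>-T})$, evaluated at $y=B_J$. By martingale convergence,
\begin{equation}\label{eq:certain}
 \pi_T(J)\to1\quad\text{almost surely as }T\to\infty .
\end{equation}
Let $S_j=(-13L_j,-12L_j]$. For $s\in S_j$ and $s'\in S_{j+1}$ we have
\begin{equation}\label{eq:geometry}
 J_{j,s}\subseteq(-3L_j,-L_j],\qquad J_{j+1,s'}\subseteq(-12L_j,-4L_j]\subseteq I_{j,s}.
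\end{equation}
Call $(j,s)$ \emph{uncertain} if $\pi_T(J_{j,s})\le2^{-2^j}$. We will find $j_0$ such that, for every $T$, with probability at least $1/2$ some $(j_0,s)$ with $s\in S_{j_0}$ is uncertain. Since $S_{j_0}$ is finite, this contradicts \eqref{eq:certain}.

\smallskip
\emph{Step 1: a finite-window approximation.} Put $\eta=1/100$. Choose $r$ and a Borel map $\hat f$ such that the bits $\hat B_t=\hat f(U_{t-r},\dots,U_t)$ satisfy $\PP(\hat B_t\ne B_t)\le\eta/48$. Let $G$ be the event that for every $n\ge1$ the sequences $B$ and $\hat B$ differ at no more than $\eta n/12$ times in $(-n,0]$. By the maximal ergodic theorem, $\PP(G)\ge3/4$. Write $\dist$ for the Hamming distance. By \eqref{eq:geometry}, on $G$ we have
\begin{equation}\label{eq:close}
 \dist(B_{J_{j,s}},\hat B_{J_{j,s}})\le\eta L_j/4\qquad\text{for all $j$ and all }s\in S_j .
\end{equation}
It is important that one event $G$ serves all scales.

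Now fix $T$, a scale $j$ with $r\le\eta L_j/16$, and $s\in S_j$. Write $I=I_{j,s}$, $J=J_{j,s}$ and $b=s+10L$. Let $P=(C^j_s,B_I)$. Let $\Lambda$ be the random set of pairs $(c,x)$ with $c\ne*$ and
\[
 \PP\big(P=(c,x)\mid U_{>-T}\big)\le2^{-k/2}.
\]
Let $\alpha$ be the restriction of $\Law(P\mid U_{>-T})$ to $\Lambda$, and let $D=D(\alpha)$ be as in Lemma \ref{lem:hash}.

Clearly $\Lambda$ and $D$ are determined by $U_{>-T}$. They are also determined by $U_{\le b}$. Indeed, $P$ is a function of $U_{\le b}$, so its conditional law given $U_{>-T}$ depends only on the $U_t$ with $-T<t\le b$. This is the only place where we need the checksums to be generated from the past.

\smallskip
\emph{Step 2: the seed stays away from $D$.} Let $E_{j,s}$ be the event $\dist(\hat B_J,D)\le\eta L/4$, where the distance to the empty set is $L$. We claim that
\begin{equation}\label{eq:seed}
 \PP(E_{j,s})\le\exp\Big(-\frac{\eta^2L_j}{32(r+1)^2}\Big).
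\end{equation}
This is a blowing-up argument of the kind used in \cite{MS94}.

First let $D_0\subseteq\{0,1\}^L$ be a deterministic set with at most $2^{3L/4+1}$ elements. The binary entropy of $\eta$ is less than $1/8$, so a Hamming ball of radius $\eta L$ has at most $2^{L/8}$ points. Since $B_J$ is uniform,
\[
 \PP\big(\dist(B_J,D_0)\le\eta L\big)\le2^{1-L/8}\le1/2 .
\]
Thus $\E\dist(B_J,D_0)\ge\eta L/2$, and $\E\dist(\hat B_J,D_0)\ge\eta L/2-\eta L/48$. Changing $U_{\le b}$ changes at most $r$ bits of $\hat B_J$. Therefore
\[
 \E\big[\dist(\hat B_J,D_0)\mid U_{\le b}\big]\ge\frac{\eta L}2-\frac{\eta L}{48}-r\ge\frac{3\eta L}8 .
\]
Since $D$ is determined by $U_{\le b}$, we may substitute $D$ for $D_0$.

Given $U_{\le b}$, the distance $\dist(\hat B_J,D)$ is a function of the $L$ independent variables $U_t$, $t\in J$. Changing one of them changes it by at most $r+1$. By the bounded differences inequality \cite{McD}, it falls below its conditional mean by $z$ or more with probability at most $\exp(-2z^2/(L(r+1)^2))$. Taking $z=\eta L/8$ gives \eqref{eq:seed}.

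\smallskip
\emph{Step 3: a good seed inherits the uncertainty.} Let $F_{j,s}$ be the event that $P\in\Lambda$, that $B_J\notin D$, and that $(j,s)$ is not uncertain. If $P\in\Lambda$, then $s$ is a $j$-marker and $h_j(B_I,B_J)=C^j_s$. So for every $y\notin D$,
\[
 \PP(P\in\Lambda,\ B_J=y\mid U_{>-T})\le\alpha\{(c,x):h_j(x,y)=c\}\le2n\,2^{-k/2}.
\]
At most $2^{2^j}$ words $y$ satisfy $\PP(B_J=y\mid U_{>-T})>2^{-2^j}$. Summing over these words, and using $2n=2^{j-2}$ and $k/2=2^{j+1}$, we get
\begin{equation}\label{eq:inherit}
 \PP(F_{j,s})\le2^{\,j-2-2^j}.
\end{equation}

\smallskip
\emph{Step 4: descent through the scales.} The probability that $S_j$ contains no $j$-marker is at most $e^{-j}$. Choose $j_0\ge3$ such that $r\le\eta L_{j_0}/16$ and
\[
 \sum_{j\ge j_0}\Big(e^{-j}+L_j\exp\Big(-\frac{\eta^2L_j}{32(r+1)^2}\Big)+L_j2^{\,j-2-2^j}\Big)\le\frac14 .
\]
This choice does not depend on $T$. By \eqref{eq:seed} and \eqref{eq:inherit}, with probability at least $1/2$ all of the following hold: $G$ occurs, each $S_j$ with $j\ge j_0$ contains a $j$-marker $s_j$, and none of the events $E_{j,s}$, $F_{j,s}$ with $j\ge j_0$ and $s\in S_j$ occurs. We work on this event.

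If $L_j\ge T$, then $J_{j,s}\subseteq(-\infty,-T]$ for all $s\in S_j$. So $B_{J_{j,s}}$ is independent of $U_{>-T}$, and $\pi_T(J_{j,s})=2^{-L_j}$. Hence $(j,s_j)$ is uncertain for all large $j$.

Suppose that $j\ge j_0$ and that $(j+1,s_{j+1})$ is uncertain. Consider the objects of Step 1 for $s=s_j$. By \eqref{eq:geometry}, $P$ determines the bits on $J_{j+1,s_{j+1}}$. So the conditional probability of the realized value of $P$ is at most $2^{-2^{j+1}}=2^{-k_j/2}$. As $s_j$ is a marker, $P\in\Lambda$. By \eqref{eq:close} and because $E_{j,s_j}$ does not occur, $B_J\notin D$. Because $F_{j,s_j}$ does not occur, $(j,s_j)$ is uncertain.

By downward induction $(j_0,s_{j_0})$ is uncertain, which is the contradiction we wanted.
\end{proof}

\begin{remark}
By Ornstein's theory \cite{Or74}, the law $\mu$ of $Y$ is Bernoulli and therefore finitely determined. On a finite state space the entropy rate is a continuous function of $\I_1$. So the Markov chains of Lemma \ref{lem:markov} converge to $\mu$ both in the information topology and in $\bar d$. Yet no subsequence converges in $\AWb$. The limit would be $\mu$, which would then have innovations by Theorem \ref{thm:main}. Thus condition \ref{it:mem} of Theorem \ref{thm:compact} cannot be replaced by compactness in $\bar d$.

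Pairing $Y$ with an independent time-reversed copy gives a finite-valued Bernoulli process which has a one-sided representation in neither direction of time.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BBBE} J.~Backhoff-Veraguas, D.~Bartl, M.~Beiglb\"ock and M.~Eder. All adapted topologies are equal. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{BBLZ} J.~Backhoff-Veraguas, M.~Beiglb\"ock, Y.~Lin and A.~Zalashko. Causal transport in discrete time and applications. \emph{SIAM J. Optim.} 27, 2017.

\bibitem{BBP} D.~Bartl, M.~Beiglb\"ock and G.~Pammer. The Wasserstein space of stochastic processes. arXiv:2104.14245.

\bibitem{BBPSZ} D.~Bartl, M.~Beiglb\"ock, G.~Pammer, S.~Schrott and X.~Zhang. The Wasserstein space of stochastic processes in continuous time. arXiv:2501.14135.

\bibitem{BL18} M.~Beiglb\"ock and D.~Lacker. Denseness of adapted processes among causal couplings. arXiv:1805.03185.

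\bibitem{BPS22} M.~Beiglb\"ock, G.~Pammer and S.~Schrott. Denseness of biadapted Monge mappings. arXiv:2210.15554.

\bibitem{BKS} R.~Burton, M.~Keane and J.~Serafin. Residuality of dynamical morphisms. \emph{Colloq. Math.} 84/85, 2000.

\bibitem{DFST} L.~Dubins, J.~Feldman, M.~Smorodinsky and B.~Tsirelson. Decreasing sequences of $\sigma$-fields and a measure change for Brownian motion. \emph{Ann. Probab.} 24, 1996.

\bibitem{Ed19} M.~Eder. Compactness in adapted weak topologies. arXiv:1905.00856.

\bibitem{Ha63} D.~L. Hanson. On the representation problem for stationary stochastic processes with trivial tail field. \emph{J. Math. Mech.} 12, 1963.

\bibitem{He96} M.~F. Hellwig. Sequential decisions under uncertainty and the maximum theorem. \emph{J. Math. Econom.} 25, 1996.

\bibitem{HR02} C.~Hoffman and D.~Rudolph. Uniform endomorphisms which are isomorphic to a Bernoulli shift. \emph{Ann. of Math.} 156, 2002.

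\bibitem{Lo62} R.~M. Loynes. The stability of a queue with non-independent inter-arrival and service times. \emph{Proc. Cambridge Philos. Soc.} 58, 1962.

\bibitem{MS94} K.~Marton and P.~C. Shields. The positive-divergence and blowing-up properties. \emph{Israel J. Math.} 86, 1994.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge University Press, 1989.

\bibitem{OMN} K.~O'Connor, K.~McGoff and A.~B. Nobel. Optimal transport for stationary Markov chains via policy iteration. \emph{J. Mach. Learn. Res.} 23, 2022.

\bibitem{Or74} D.~S. Ornstein. \emph{Ergodic Theory, Randomness, and Dynamical Systems}. Yale University Press, 1974.

\bibitem{OW75} D.~S. Ornstein and B.~Weiss. Unilateral codings of Bernoulli systems. \emph{Israel J. Math.} 21, 1975.

\bibitem{PP12} G.~Ch. Pflug and A.~Pichler. A distance for multistage stochastic optimization models. \emph{SIAM J. Optim.} 22, 2012.

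\bibitem{Ro59} M.~Rosenblatt. Stationary processes as shifts of functions of independent random variables. \emph{J. Math. Mech.} 8, 1959.

\bibitem{Ro09} M.~Rosenblatt. A comment on a conjecture of N.~Wiener. \emph{Statist. Probab. Lett.} 79, 2009.

\bibitem{Ve95} A.~M. Vershik. Theory of decreasing sequences of measurable partitions. \emph{St. Petersburg Math. J.} 6, 1995.

\bibitem{WC81} M.~N. Wegman and J.~L. Carter. New hash functions and their use in authentication and set equality. \emph{J. Comput. System Sci.} 22, 1981.

\bibitem{Wi58} N.~Wiener. \emph{Nonlinear Problems in Random Theory}. MIT Press, 1958.

\bibitem{Wu05} W.~B. Wu. Nonlinear system theory: another look at dependence. \emph{Proc. Natl. Acad. Sci. USA} 102, 2005.

\end{thebibliography}

\end{document}
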